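\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\def\sF{\mathscr F}
\def\I{\mathcal I} \def\cC{\mathcal C} \def\cE{\mathcal E} \def\cG{\mathcal G}
\def\cL{\mathcal L} \def\cB{\mathcal B} \def\cO{\mathcal O} \def\M{\mathfrak M}
\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\E{{\mathbb E}} \def\X{{\mathbb X}}
\def\le{\leqslant} \def\ge{\geqslant} \def\eps{{\varepsilon}} \def\lle{\preccurlyeq}
\def\ov{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\rad}{rad}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theorem}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title[Simultaneous Non-vanishing of Twists of Fixed Order]{Simultaneous Non-vanishing of Hecke L-Functions Twisted by Characters of Fixed Order}
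\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\ge3$, let $F$ be a number field containing the $r$-th roots of unity, and let $\eta_1,\eta_2$ be any two Hecke characters of $F$. We prove unconditionally that $L(1/2,\eta_1\chi)L(1/2,\eta_2\chi)\ne0$ for a positive proportion of all characters $\chi$ of order $r$, ordered by conductor. In particular, if an elliptic curve over $F$ has complex multiplication defined over $F$, then a positive proportion of its twists by characters of order $r$ have non-zero central $L$-value.
\end{abstract}

\maketitle

\section{Introduction}

Chowla \cite{Chow} conjectured that a quadratic Dirichlet $L$-function never vanishes at $s=1/2$, and Soundararajan \cite{Sound} proved this for at least $7/8$ of the characters $\chi_{8d}$. For characters of a fixed order $r\ge3$, the Katz--Sarnak philosophy predicts that almost every twist of a given $L$-function is non-zero at the central point.

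The first results for cubic and higher order characters, due to Luo \cite{Luo}, Baier and Young \cite{BaYo}, and Blomer, Goldmakher and Louvel \cite{BGL}, gave sets of density zero. Over the Eisenstein field $\Q(\omega)$, and assuming the Generalized Riemann Hypothesis (GRH), a positive proportion was obtained by David and G\"ulo\u{g}lu \cite{DG} for the thin family of cubic symbols with square-free modulus, and by G\"ulo\u{g}lu and Yesilyurt \cite{GY} for the complete family. The complete family has $\asymp X\log X$ members with conductor of norm at most $X$. G\"ulo\u{g}lu \cite{Gul}, whose paper is our starting point, showed without GRH that $\gg X^{5/6-\eps}$ of them have $L(1/2,\chi)\ne0$.

Unconditional positive proportions are recent. David, de Faveri, Dunn and Stucky \cite{DDDS} obtained $14\%$ in the thin cubic family, and Castillo, de Faveri and Dunn \cite{CDD} treated quartic twists over $\Q(i)$. Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP} treated every $r\ge3$ over fields containing the $2r$-th roots of unity, with the residue symbols ordered by the norm of the modulus. For cubic characters ordered by conductor, de Faveri \cite{dF} bounded the second moment by $X^{1+\eps}$.

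These unconditional results concern one $L$-function of degree one, and the proportions are far below $1/2$. They therefore say nothing about a product of two $L$-functions, such as the $L$-function of a CM elliptic curve. For the family of all Dirichlet characters to a prime modulus, Zacharias \cite{Zach} deduced simultaneous non-vanishing for a positive proportion from a mollified fourth moment. No such moment is known without GRH for characters of fixed order. We show that it is not needed.

Let $\sF_r(X)$ be the set of Hecke characters of $F$ of order exactly $r$ whose conductor has norm at most $X$.

\begin{theorem}\label{thm:main}
Let $r\ge3$, let $F$ be a number field containing the $r$-th roots of unity, and let $\eta_1,\eta_2$ be unitary Hecke characters of $F$, of finite or infinite order. Then, for all large $X$,
\[
\#\bigl\{\chi\in\sF_r(X): L(1/2,\eta_1\chi)\,L(1/2,\eta_2\chi)\ne0\bigr\}\gg X(\log X)^{r-2}\gg\#\sF_r(X).
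\]
One may also require $\chi$ to be trivial at every place of a given finite set. The implied constants depend on $F,r,\eta_1,\eta_2$ and that set.
\end{theorem}

For $F=\Q(\omega)$ and $r=3$, the characters trivial at $\sqrt{-3}$ belong to the family of \cite{Gul}. So the special case $\eta_1=\eta_2=1$ replaces $X^{5/6-\eps}$ by the true order $X\log X$. To our knowledge, Theorem \ref{thm:main} is the first unconditional positive proportion result for $L$-functions of degree two twisted by characters of a fixed order $r\ge3$.

\begin{cor}\label{cor:CM}
Let $F$ and $r$ be as above, and let $E/F$ be an elliptic curve with complex multiplication defined over $F$. Then $L(E,\chi,1)\neq0$ for a positive proportion of $\chi\in\sF_r(X)$. If $F=\Q(\omega)$ and $E$ is a curve $y^2=x^3+D$, then $E(F')$ and $E(F)$ have the same rank for a positive proportion of the cyclic cubic extensions $F'/F$.
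\end{cor}

Indeed, by Deuring's theorem $L(E,\chi,s+1/2)=L(s,\psi\chi)L(s,\ov\psi\chi)$ for a unitary Hecke character $\psi$. In the second assertion the gain in rank is the sum of the ranks of the two cubic twists of $E$ attached to $\psi\chi$ and $\psi\ov\chi$. Both have non-zero central $L$-value, hence rank zero by Coates and Wiles \cite{CW}.

We now describe the proof. We multiply each $L$-function by a very short mollifier, and we evaluate a mixed moment against two much longer amplifiers. We then remove from the first $L$-function the terms whose norm is within a small power of $X$ of $\sqrt X$. These are the terms that put a mollified fourth moment out of reach. Because of the amplifiers, second moments suffice to show that they carry only part of the mixed moment. The remaining terms have a bounded mollified third moment, and H\"older's inequality finishes the proof. The moment estimates rest on a Lindel\"of-on-average bound for the unmollified fourth moment (Proposition \ref{prop:fourth}), which we prove by a recursion. We use neither a large sieve inequality nor metaplectic forms.

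Several ingredients have antecedents. Enlarging a dual sum with auxiliary primes inside a Poisson recursion is due to Heath-Brown \cite{HB95,HB00}, and was developed in \cite{BGL,dF}. Recursions with two Poisson summations, and the use of sixth powers to repeat a character, occur for sextic characters in \cite{OAI}. Separating the last terms of an approximate functional equation is a device used in \cite{Sound4}, and testing against partial sums of the $L$-function goes back to \cite{RS}.

\section{Preliminary}

\subsection{Notation}
Hecke characters are unitary. We write $L(s,\psi)$ for the finite part of the primitive $L$-function, and $L^S(s,\psi)$ when the Euler factors at $S$ are omitted. A \emph{test function} is a smooth function supported in a fixed compact subset of $(0,\infty)$, and $\widetilde V(s)=\int_0^\infty V(y)y^{s-1}dy$.

We write $U\lle U'$ if for every $\eps>0$ there is an $A$ with $|U|\le A\,\Pi^\eps\,\Xi^A\,U'$. Here $\Pi$ is the product of $2+y$ over the size parameters $y$ involved (lengths of sums, norms of twists, and $1/\lambda$ in Lemma \ref{lem:return}). The number $\Xi$ is $2$ plus the sum of the absolute values of the real shifts and the $C^A$-norms of the test functions involved. The constant $A$ may depend on $F$, $r$, the set $S$, and the characters from the group $\Theta$ defined below. All our integrals over shifts carry rapidly decaying weights, so powers of $\Xi$ are harmless.

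\subsection{Characters of order $r$}
We use a variant of the construction in \cite{FHL}. Fix a finite set $S$ of places containing the infinite places, the set given in Theorem \ref{thm:main}, the primes dividing $r\operatorname{disc}F$, the primes of norm at most $100$, and the primes where $\eta_1$ or $\eta_2$ ramifies. Take $S$ so large that the ring $\cO_S$ of $S$-integers is a principal ideal domain.

The group $\cO_S^\times/\cO_S^{\times r}\cong(\Z/r\Z)^{\#S}$ embeds in $\prod_{v\in S}F_v^\times/F_v^{\times r}$, because $F$ has no non-trivial unramified abelian extension split at $S$. Being an injective $\Z/r\Z$-module, it has a complement $H$. For each prime ideal outside $S$ choose a generator $p\in\cO_S$ whose class lies in $H$, and let $\I$ be the monoid generated by these $p$. We identify $\I$ with the integral ideals prime to $S$, and all arithmetic variables run over $\I$. We write $|n|$ for the norm of the ideal $n$ and $[n]\in H$ for its class.

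Let $\chi_c(n)=(c/n)_r$ be the power residue symbol. It is completely multiplicative in both variables and vanishes when $(c,n)\ne1$. By the reciprocity law \cite[Exercise 2]{CF},
\begin{equation}\label{recip}
\chi_c(n)=\langle c,n\rangle\,\chi_n(c),
\end{equation}
where $\langle\ ,\ \rangle$ is a bicharacter of $H$. The function $\chi_c$ is induced by a Hecke character whose components at $S$ depend only on $[c]$, and are trivial if $[c]=1$. Its conductor outside $S$ has norm
\[
q(c)=\prod_{r\,\nmid\, v_p(c)}|p|.
\]

Let $\Theta$ be the group of Hecke characters that are unramified outside $S$ and trivial on the positive reals, embedded diagonally at infinity. Every Hecke character unramified outside $S$ has the form $\theta(n)|n|^{it}$ with $\theta\in\Theta$, and the characters of $H$ form a subgroup $\widehat H\subset\Theta$. For $\theta\in\Theta$, the function $L(s,\theta\chi_c)$ is entire unless $\theta=1$ and $c$ is an $r$-th power.

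Let $\rho$ be the residue of $\zeta_F^S$ at $1$. The mean value of a function $\Phi$ on $\I$ is
\[
\M(\Phi)=\lim_{y\to\infty}\frac1{\rho y}\sum_{|c|\le y}\Phi(c).
\]

\subsection{Gauss sums and functional equations}
Tate's functional equation \cite[\S3]{Tate} reads
\begin{equation}\label{tate}
L^S(w,\psi)=\cG_\psi(w)\prod_{p\notin S}\epsilon_p(w,\psi)\cdot L^S(1-w,\ov\psi),
\end{equation}
where $\cG_\psi$ is the product of the local gamma factors at $S$. It is holomorphic for $\re w<1$, has polynomial growth in closed vertical strips there, and has modulus one at $w=1/2$. Since $F$ is totally complex, $\cG_\psi(0)=0$ when $\psi$ has finite order.

For $p\notin S$ the factor $\epsilon_p$ is $1$ if $\psi$ is unramified at $p$. If the conductor exponent is one, then $\epsilon_p(w,\psi)=\epsilon_p(\psi)|p|^{1/2-w}$, where $\epsilon_p(\psi)$ is a normalized Gauss sum. In that case
\begin{equation}\label{epsrules}
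|\epsilon_p(\psi)|=1,\qquad \epsilon_p(\ov\psi)=\psi_p(-1)\ov{\epsilon_p(\psi)},\qquad \epsilon_p(\psi\psi')=\psi'(p)\epsilon_p(\psi)
\end{equation}
for $\psi'$ unramified at $p$. Put $\gamma(n)=\prod_{p\mid n}\epsilon_p(\chi_n)$ for square-free $n$, and $\gamma(n)=0$ otherwise. Then, for all $m$ and $n$,
\begin{equation}\label{twistedmult}
\gamma(mn)=\gamma(m)\gamma(n)\chi_m(n)^2\langle n,m\rangle.
\end{equation}

\begin{lem}\label{lem:FE}
Let $\vartheta\in\Theta$, let $\ell$ be $r$-th power free, and put $\ell_0=\rad\ell$. Let $n_1n_2$ be square-free and prime to $\ell$, and put $\psi(c)=\vartheta(c)\chi_c(\ell n_1)\ov{\chi_c(n_2)}$. Then
\[
\frac{L^S(w,\psi)}{L^S(1-w,\ov\psi)}=\cG(w)\,\gamma(n_1)\ov{\gamma(n_2)}\,(\vartheta\chi_\ell)(n_1n_2)\,\chi_{\ell_0}(n_1)\ov{\chi_{\ell_0}(n_2)}\,|\ell_0n_1n_2|^{1/2-w},
\]
where $\cG$ is $\cG_\psi$ times a constant of modulus one, and depends only on $\vartheta,\ell,[n_1],[n_2]$.
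\end{lem}

\begin{proof}
By \eqref{recip}, $\psi=\vartheta\nu\chi_\ell\chi_{n_1}\ov\chi_{n_2}$, where $\nu\in\widehat H$ is determined by the classes of $\ell,n_1,n_2$. Apply \eqref{epsrules} at each prime dividing $\ell_0n_1n_2$. Besides the displayed factors and a constant depending on $\vartheta,\nu,\ell$, this produces $\nu(n_1n_2)$, the factor $\chi_{n_1}(n_2)\ov{\chi_{n_2}(n_1)}$, the ratios $\chi_{n_i}(\ell_0)/\chi_{\ell_0}(n_i)$, and $\prod_{p\mid n_2}\chi_{n_2,p}(-1)=\prod_{v\in S}\chi_{n_2,v}(-1)$. All of these depend only on classes.
\end{proof}

For fixed $\vartheta$ only finitely many functions $\cG_\psi$ occur. When using the lemma we always expand the dependence of $\cG$ on $[n_1]$ and $[n_2]$ in characters of $H$.

In the same way, if $y$ is $r$-th power free and $[y]=1$, then
\begin{equation}\label{FEeta}
L^S(\tfrac12+s,\eta_i\chi_y)=\epsilon(y)\,\eta_i(\rad y)\,\cG_{\eta_i}(\tfrac12+s)\,q(y)^{-s}L^S(\tfrac12-s,\ov{\eta_i\chi_y}),
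\end{equation}
where $\epsilon(y)$ has modulus one and does not depend on $i$.

\section{Fourth Moment}

\begin{prop}\label{prop:fourth}
For $\theta\in\Theta$, $g\in\I$, $t\in\R$ and $C\ge1$,
\[
\sum_{|c|\le C}|L(\tfrac12+it,\theta\chi_{cg})|^4\lle Cq(g).
\]
\end{prop}

Write $q=q(g)$. Let $\mathbf H(\xi)$ be the assertion that this sum is $\lle(Cq)^{1+\xi}$ for all $\theta,g,t,C$. The convexity bound gives $\mathbf H(1)$. We shall show that $\mathbf H(\xi)$ implies $\mathbf H(\xi-\xi/(18r))$ for $0<\xi\le1$.

\subsection{Two kinds of sums}
Let $j\in\{1,2\}$, and take $\theta_i\in\Theta$ and real shifts $t_i$ for $1\le i\le j$. Let $\alpha$ be the multiplicative function supported on square-free $n$ with $\alpha(p)=\sum_{i\le j}\theta_i(p)|p|^{it_i}$. Twisting $\alpha$ by an element of $\Theta$ gives a function of the same kind with the same shifts. For $y\in\I$ put
\begin{align*}
A(y;V,N)&=\sum_n\frac{\alpha(n)\chi_y(n)}{|n|^{1/2}}V\Bigl(\frac{|n|}N\Bigr),\\
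B(y;V,N)&=\sum_n\frac{\alpha(n)\gamma(n)\ov{\chi_y(n)}}{|n|^{1/2}}V\Bigl(\frac{|n|}N\Bigr).
\end{align*}
We call a test function $V$ \emph{$\sigma$-null} if $\widetilde V(s)/\prod_{i\le j}(s-\sigma-it_i)$ is entire.

The series $D(u;y)=\sum_n\alpha(n)\chi_y(n)|n|^{-u}$ equals $\prod_iL(u-it_i,\theta_i\chi_y)$ times an Euler product. For $\re u\ge1/2+\eps$, this product and its inverse are holomorphic and $\ll|y|^\eps$. Shifting the contour in
\[
A(y;V,N)=\frac1{2\pi i}\int_{(2)}\widetilde V(s)N^sD(\tfrac12+s;y)\,ds
\]
gives $A=A^\flat+A^\sharp$. Here $A^\flat$ is the integral over $\re s=\eps$, and $A^\sharp$ is the integral over the boundary of the union of the discs $|s-\frac12-it_i|\le\eps$. The term $A^\sharp$ vanishes unless $y$ is an $r$-th power, and it vanishes for all $y$ if $V$ is $\frac12$-null.

By the Phragm\'en--Lindel\"of principle, applied to the vector $\bigl((u-1)L(u,\theta\chi_{cg})\bigr)_c$ in $\ell^4$, the bound $\mathbf H(\xi)$ persists on $\re u=1/2+\eps$. H\"older's inequality then gives
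\begin{equation}\label{Aflat}
\sum_{|c|\le C}|A^\flat(cg;V,N)|^{4/j}\lle(Cq)^{1+\xi},\qquad \sum_{|c|\le C}|A^\flat(cg;V,N)|^{2}\lle(Cq)^{1+\xi}.
\end{equation}

\subsection{Sums of Gauss sums}

\begin{lem}\label{lem:gauss}
Assume $\mathbf H(\xi)$ with $0\le\xi\le1$. If $V$ is $\frac1r$-null and $K\ge1$, then
\[
\sum_{|k|\le K}|B(kg;V,N)|^2\lle K+K^{1/r}\bigl(qN^{1+\xi}\bigr)^{1-1/r}.
\]
\end{lem}

\begin{proof}
We may assume $N\ge1$. Put $Q=qN^{1+\xi}$.

\emph{The case $K\ge Q$.} Let $W\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Open the square in $\sum_kW(|k|/K)|B(kg;V,N)|^2$, and write the two variables as $en_1,en_2$ with $(n_1,n_2)=1$. After detecting $(k,e)=1$ by M\"obius inversion, the sum over $k$ becomes
\[
\sum_{d\mid e}\mu(d)\psi(d)\,\frac1{2\pi i}\int_{(2)}\widetilde W(w)\Bigl(\frac K{|d|}\Bigr)^wL^S(w,\psi)\,dw,\qquad\psi(k)=\chi_k(n_2)\ov{\chi_k(n_1)}.
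\]
Move to $\re w=-\xi-\eps$ and apply Lemma \ref{lem:FE}. The only pole of $\widetilde W$, at $w=0$, is cancelled by the zero of $\cG$. The pole at $w=1$ occurs only for $n_1=n_2=1$, and contributes $\lle K$ in total.

The factor $\ov{\gamma(n_1)}\gamma(n_2)$ from the functional equation cancels the Gauss sums in the coefficients, by \eqref{twistedmult}. Remove the condition $(n_1,n_2)=1$ by a M\"obius sum over $f\mid(n_1,n_2)$. What remains is a sum over $|ef|\ll N$ and $d\mid e$, with coefficients $\lle|ef|^{-1}$, of $O(1)$ integrals
\begin{equation}\label{dual1}
\int\widetilde W(w)\cG(w)\Bigl(\frac K{|d|}\Bigr)^w\Bigl(\frac N{|e|}\Bigr)^{1-2w}\sum_{(c,f)=1}\frac{A_1(cg';V_w,N')\,\ov{A_2(cg';V_{\bar w},N')}}{|c|^{1-w}}\,dw.
\end{equation}
Here $V_w(y)=y^{1/2-w}V(y)$, $N'=N/|ef|$ and $g'=e^2(dg)^{r-1}f^r$, so that $q(g')\le q|e|$. The sums $A_1,A_2$ are formed with twists of $\alpha$ by elements of $\widehat H$. It suffices to show that \eqref{dual1} is $\lle K$. We split each $A_i$ as $A_i^\flat+A_i^\sharp$.

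By \eqref{Aflat}, and since $K\ge Nq$, the term $A_1^\flat\ov{A_2^\flat}$ contributes
\[
\lle\Bigl(\frac K{|d|}\Bigr)^{-\xi}\Bigl(\frac N{|e|}\Bigr)^{1+2\xi}(q|e|)^{1+\xi}\le Nq\Bigl(\frac{N^2q}K\Bigr)^\xi\le Q\le K.
\]
In the other three terms $c=c_0m^r$, where $c_0$ is the $r$-th power free element for which $c_0g'$ is an $r$-th power. For these $c$ we have $A_i^\flat\lle1$ and $A_i^\sharp\lle N'^{1/2}$. In the two mixed terms we move to $\re w=1/2$, where the sum over $m$ converges because $r\ge3$. They contribute $\lle(KN)^{1/2}\le K$.

In the term $A_1^\sharp\ov{A_2^\sharp}$ we insert the loop integrals, in variables $s_1,s_2$, and sum over $m$ first. We have
\[
D(u;c_0m^rg')=D(u;c_0g')\prod_{p\mid m,\ p\nmid c_0g'}\bigl(1+\alpha(p)|p|^{-u}\bigr)^{-1},
\]
and $\re u\ge1-\eps$ on and inside the loops. Hence the sum over $m$ equals $\zeta_F^S(r-rw)$ times an Euler product that is holomorphic and $\lle1$ for $\re w\le1-\eps$ and $s_1,s_2$ on or inside the loops. The only possible pole is at $w=1-1/r$. In its residue, the integrand in $s_1$ is
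\[
\widetilde V(s_1-\tfrac12+\tfrac1r)\,D(\tfrac12+s_1;c_0g')
\]
times a holomorphic function. As $V$ is $\frac1r$-null, this has no pole inside the loop, so the residue is zero. We may therefore move to $\re w=1-\eps$, where the integral is $\lle K(N/|e|)^{-1}N'\le K$.

\emph{The case $K<Q$.} Let $P$ be a large constant multiple of $(Q/K)^{1/r}$, so that there are $\gg P/\log P$ primes with $P<|p|\le2P$. For such a prime, separate the terms with $p\mid n$. By \eqref{twistedmult},
\[
B(kg;V,N)=B(kp^rg;V,N)+\frac{\alpha(p)\gamma(p)\ov{\chi_{kg}(p)}}{|p|^{1/2}}\,B'\Bigl(kp^{r-2}g;V,\frac N{|p|}\Bigr),
\]
where $B'$ is formed with a twist of $\alpha$ by an element of $\widehat H$. Take squares of absolute values, sum over $k$, and average over $p$. An element of norm at most $K(2P)^r$ has $\lle1$ representations as $kp^r$, so by the first case the first term contributes $\lle P^{-1}KP^r$. The second term contributes $\lle P^{-1}KP^r$ for each single $p$, again by the first case. Finally, $KP^{r-1}\asymp K^{1/r}Q^{1-1/r}$.
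\end{proof}

\subsection{Return to the characters}
Let $A_1,A_2$ be formed with two functions $\alpha_1,\alpha_2$ and with $\frac12$-null test functions $V_1,V_2$. Let $W$ be a test function, $\vartheta\in\Theta$, and let $\ell$ be $r$-th power free with $\ell_0=\rad\ell$ dividing $g$. Put
\begin{gather*}
\Phi(c)=\vartheta(c)\chi_c(\ell)A_1(cg;V_1,N_1)\ov{A_2(cg;V_2,N_2)},\\
\cE(C,N_1,N_2)=\sum_cW(|c|/C)\Phi(c)-\rho\widetilde W(1)C\,\M(\Phi).
\end{gather*}
Only the terms with equal variables contribute to $\M(\Phi)$, so $\M(\Phi)\lle1$.

\begin{lem}\label{lem:return}
Assume $\mathbf H(\xi)$ with $0\le\xi\le1$. Let $C\ge1$, $0<\lambda\le1$ and $N=\max(1,N_1,N_2)$. Then
\[
\cE\lle\lambda^{1/6}(Cq)^{1+\xi}+\frac{C|\ell|^{1/2}}{\lambda^2}\prod_{i=1}^2\Bigl(\frac{N_i}C+\Bigl(\frac{N_i}C\Bigr)^{1/r}(qN^\xi)^{1-1/r}\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Introduce $e,d,f$ as in the previous proof and apply Lemma \ref{lem:FE} to the sum over $c$. The pole at $w=1$ gives exactly $\rho\widetilde W(1)C\,\M(\Phi)$. Put $Y=|\ell_0|N_1N_2/|e|^2$. Then $\cE$ is a sum over $|ef|\ll N$ and $d\mid e$ of $O(1)$ integrals
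\begin{multline}\label{dual2}
\int_{(-1)}\widetilde W(w)\cG(w)\Bigl(\frac C{|d|}\Bigr)^wY^{1/2-w}\sum_{(k,f)=1}\frac{\ov{\vartheta(k)\chi_k(\ell)}}{|k|^{1-w}}\\
\cdot B_1\Bigl(kg_1;V_{1,w},\frac{N_1}{|ef|}\Bigr)\ov{B_2\Bigl(kg_2;V_{2,\bar w},\frac{N_2}{|ef|}\Bigr)}\,dw,
\end{multline}
with coefficients that are $\lle|ef|^{-1}$ and independent of $C,N_1,N_2$. Here $B_i$ is formed with a twist of $\alpha_i$ by an element of $\vartheta^{\pm1}\widehat H$, and
\[
g_1=(gd\ell\ell_0)^{r-1}e^rf^{r-2},\qquad g_2=(gd\ell_0)^{r-1}\ell e^rf^{r-2},\qquad q(g_i)\le q|df\ell_0|.
\]

The weights $V_{i,w}$ need not be $\frac1r$-null, so we take differences. Let $\mathsf T_i$ be the operation that replaces $(C,N_i)$ by $(\lambda C,\lambda N_i)$, and put
\[
\cE^*=\prod_{i=1}^2\prod_t\bigl(1-\lambda^{-1/2-1/r-it}\,\mathsf T_i\bigr)\cE,
\]
where $t$ runs over the one or two shifts of $\alpha_i$. By \eqref{Aflat} we have $\cE(C',N_1',N_2')\lle C'q(Cq)^\xi$ for $0<C'\le C$ and $N_i'\le N_i$; for very small $C'$ the sum over $c$ is empty. Since $1-\frac12-\frac1r\ge\frac16$, it follows that
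\[
\cE-\cE^*\lle\lambda^{1/6}(Cq)^{1+\xi}.
\]

The operation $\mathsf T_i$ multiplies $(C/|d|)^wY^{1/2-w}$ by $\lambda^{1/2}$. Hence $\cE^*$ is given by the integrals \eqref{dual2} with $B_i$ replaced by a sum $B_i^*$ whose weight has Mellin transform
\[
\widetilde V_{i,w}(s)\prod_t\bigl(1-\lambda^{s-1/r-it}\bigr)=\widetilde V_{i,w}(s)\prod_t\Bigl((s-\tfrac1r-it)\int_\lambda^1u^{s-1/r-it}\frac{du}u\Bigr),
\]
with $\bar w$ in place of $w$ when $i=2$. Thus $B_i^*$ is a superposition, of total mass $\ll\lambda^{-2/r}\le\lambda^{-1}$, of sums $B_i$ with $\frac1r$-null test functions and lengths at most $N_i/|ef|$. Put $M_i=|d\ell_0|N_i/|e|$. Lemma \ref{lem:gauss} gives
\[
\sum_{|k|\le K}|B_i^*|^2\lle\lambda^{-2}J_i(K),\qquad J_i(K)=K+K^{1/r}(qN^\xi M_i)^{1-1/r}.
\]

Let $K_0=|d|Y/C$, and split the sum over $k$ into dyadic blocks $|k|\asymp K$. For $K\le K_0$ move to $\re w=1-\eps$, and for $K>K_0$ stay on $\re w=-1$. By the Cauchy--Schwarz inequality, each integral is
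\[
\lle\frac{C}{\lambda^2|d|Y^{1/2}}\sum_K\min\Bigl(1,\frac{K_0^2}{K^2}\Bigr)\bigl(J_1(K)J_2(K)\bigr)^{1/2}\lle\frac{C\bigl(J_1(K_0)J_2(K_0)\bigr)^{1/2}}{\lambda^2|d|Y^{1/2}}.
\]
Now use $K_0/M_1\le N_2/C$, $K_0/M_2\le N_1/C$ and $M_1M_2=|d|^2|\ell_0|Y$, and sum over $e,d,f$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fourth}}
Assume $\mathbf H(\xi)$. Put $Q=Cq$ and $\xi'=\xi-\xi/(18r)$, and take $\alpha(p)=2\theta(p)$. Apply Lemma \ref{lem:return} with $\vartheta=1$, $\ell=1$ and $\lambda=Q^{-\xi/(3r)}$. For $\frac12$-null $V$ and $N\le Q^{1+\eps}$ it gives
\begin{equation}\label{improved}
\sum_{C/2<|c|\le C}|A(cg;V,N)|^2\lle Q^{O(\eps)}\bigl(\lambda^{1/6}Q^{1+\xi}+\lambda^{-2}Q^{1+\xi-\xi/r}\bigr)\ll Q^{1+\xi'+O(\eps)}.
\end{equation}

Let $\psi=\theta\chi_{cg}$, with completed $L$-function $\Lambda(u)=\mathfrak f^{u/2}L_\infty(u)L(u,\psi)$. Here $\mathfrak f\ll Q$, and $L_\infty$ depends only on $\theta$. Put $u=\frac12+it+z$. Integrating $(u(u-1)\Lambda(u))^2e^{z^2}/z$ over $\re z=\pm2$ and using the functional equation, we get
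\[
|L(\tfrac12+it,\psi)|^2\ll\Bigl|\int_{(2)}u^2(u-1)^2L(u,\psi)^2\,\mathfrak f^z\frac{L_\infty(u)^2}{L_\infty(\frac12+it)^2}\,e^{z^2}\frac{dz}z\Bigr|.
\]
Write $L(u,\psi)^2$ as $D(u;cg)$ times an Euler product that is $\lle1$ for $\re u\ge1/2+\eps$. Let $\varpi$ be a test function with $\sum_N\varpi(y/N)=1$ for $y>0$, where $N$ runs over the integral powers of $2$. Then
\[
(u-1)^2D(u;cg)=\sum_NN^{1/2-u}A(cg;V,N),\qquad V(y)=\Bigl(y\frac d{dy}+\frac12\Bigr)^2\bigl(y^{1/2-u}\varpi(y)\bigr),
\]
and this $V$ is $\frac12$-null. The terms with $N>Q^{1+\eps}$ contribute $\lle1$, as one sees by moving the contour far to the right. In the other terms we move to $\re z=\eps$, apply the Cauchy--Schwarz inequality, and use \eqref{improved}. Summing over dyadic ranges of $c$ gives $\mathbf H(\xi')$. By iteration $\mathbf H(\xi)$ holds for every $\xi>0$, which is the proposition. \qed

\medskip
We may now take $\xi=0$ in \eqref{Aflat} and in Lemma \ref{lem:return}. The choice $\lambda=C^{-\beta/(12r)}$ gives a power saving.

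\begin{cor}\label{cor:saving}
Let $0<\beta<1$. If $N_1\le C^{1-\beta}$ and $N_2\le C^{1+\beta/(2r)}$, then $\cE(C,N_1,N_2)\lle q|\ell|\,C^{1-\beta/(72r)}$.
\end{cor}

\section{Mollified Moments}

From now on $X$ is large, $\cL=\log X$, and $\eta_i=\theta_i|\cdot|^{it_i}$ with $\theta_i\in\Theta$. We assume $\eta_1\ne\eta_2$. This loses nothing, since the theorem for a pair $(\eta_1,\eta_2)$ implies it for $(\eta_1,\eta_1)$.

\subsection{The family and its model}
Let $b$ be $r$-th power free with $|b|\le X^{1/10}$. Put $C=X/q(b)$ and
\[
\cC=\{c\ \text{square-free}:(c,b)=1,\ [cb]=1\},\qquad\Delta_b=\M(1_\cC)=\frac1{\#H\,\zeta_F^S(2)}\prod_{p\mid b}\frac{|p|}{|p|+1}.
\]
Fix a non-zero test function $W\ge0$ supported in $[1/2,1]$, and define
\[
\Av\Phi=\frac1{\rho\widetilde W(1)\Delta_bC}\sum_{c\in\cC}W(|c|/C)\Phi(c).
\]
Inside $\Av$ we always write $\chi=\chi_{cb}$ and $x=|c|/C$. The conductor of $\chi$ has norm $xX$. All estimates below are uniform in $b$.

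Let $\X$ be a random completely multiplicative function with independent values at primes. For $p\mid b$ let $\X(p)=0$. For $p\nmid b$ let $\X(p)=0$ with probability $1/(|p|+1)$, and let $\X(p)$ otherwise be uniform on the $r$-th roots of unity. Define $\X'$ in the same way with probability $1/|p|$. Taking the residue at $1$ of the Dirichlet series in $c$ gives, for $\vartheta\in\Theta$,
\begin{equation}\label{means}
\begin{split}
\M\bigl(1_\cC(c)\vartheta(c)\chi_{cb}(n)\ov{\chi_{cb}(n')}\bigr)&=1_{\vartheta\in\widehat H}\,\ov{\vartheta(b)}\,\Delta_b\,\E\,\X(n)\ov{\X(n')},\\
\M\bigl(1_{(c,b)=1}\chi_{cb}(n)\ov{\chi_{cb}(n')}\bigr)&=\Delta_b'\,\E\,\X'(n)\ov{\X'(n')},
\end{split}
\end{equation}
where $\Delta'_b=\prod_{p\mid b}(1-|p|^{-1})\asymp\Delta_b$.

\subsection{Smooth sums}
A \emph{profile} is a fixed smooth function $f:\R\to\R$ that has compactly supported derivative and vanishes on some interval $[a,\infty)$. Put $\widehat f(z)=-z^{-1}\int f'(u)e^{uz}du$, so that $f(u)=\frac1{2\pi i}\int_{(1)}\widehat f(z)e^{-uz}dz$. We use the kernels
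\[
k_i(s)=\Bigl(1-\frac s{\frac12+it_i}\Bigr)\Bigl(1+\frac s{\frac12-it_i}\Bigr),\qquad k_i^*(s)=x^sk_i(s)\,\ov{\cG_{\eta_i}(\tfrac12-\bar s)/\cG_{\eta_i}(\tfrac12)}.
\]
Both are holomorphic for $\re s>-1/2$ and have polynomial growth in closed vertical strips there. Both equal $1$ at $s=0$ and vanish at $s=\frac12+it_i$. For completely multiplicative $\chi$ with $|\chi|\le1$, put
\[
P_i[f]=\sum_n\frac{\eta_i(n)\chi(n)}{|n|^{1/2}}v(|n|),\qquad v(y)=\frac1{2\pi i}\int_{(1)}\widehat f(z)k_i(z/\cL)y^{-z/\cL}dz,
\]
and define $P_i^*[f]$ in the same way with $k_i^*$. We call these \emph{smooth sums of length $X^a$}. Using the lines $\re z=1$ and $\re z=A\cL$, we see that
\begin{equation}\label{vbound}
y^lv^{(l)}(y)\ll_{l,A}\min\bigl(1,(X^a/y)^A\bigr)\qquad(y\ge1/4).
\end{equation}
The derivatives with respect to $x$ satisfy the same bounds.

Suppose that $f=1$ near $-\infty$, and put $f^*(u)=1-f(1-u)$. Then $\widehat{f^*}(z)=-e^z\widehat f(-z)$. For $\chi$ in our family, write $P_i[f]$ as an integral of $L^S(\frac12+z/\cL,\eta_i\chi)$ over $\re z=\cL$, move to $\re z=-\cL$, and apply \eqref{FEeta}. This gives
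\begin{equation}\label{AFE}
L_i:=L^S(\tfrac12,\eta_i\chi)=P_i[f]+\epsilon_i\ov{P_i^*[f^*]},\qquad L_i=\epsilon_i\ov{L_i},
\end{equation}
where $\epsilon_i=\epsilon(cb)\eta_i(c\rad b)\cG_{\eta_i}(\frac12)$ has modulus one.

\subsection{Comparison with the model}

\begin{prop}\label{prop:transfer}
For each $0<\beta<1$ there is a $\kappa=\kappa(\beta)\in(0,1/20)$ with the following property. Let $|b|\le X^\kappa$ and $T=\sum_{|n|,|n'|\le X^\kappa}\tau(n,n')\chi(n)\ov{\chi(n')}$, with $\tau\ll1$.
\begin{enumerate}
\item[(i)] Let $P,P'$ be smooth sums of lengths $X^{1-\beta}$ and $X^{1+\kappa}$, and let $\vartheta$ be a fixed Hecke character unramified outside $S$. Then
\[
\Av\bigl(\vartheta(c)P\ov{P'}T\bigr)=\int_{1/2}^1\E\,(P\ov{P'}T)(\X)\,d\mu_\vartheta(x)+o(1),
\]
where $\mu_\vartheta$ has total variation at most $1$, and is a probability measure when $\vartheta=1$.
\item[(ii)] If $P$ is a smooth sum of length $X^{(1-\beta)/2}$, then
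\[
\Av|PT|^3\ll1+\sup_x\E\,|(PT)(\X')|^4.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: dyadic sums.} Since the kernels vanish at $\frac12+it_i$, we have $v=(y\frac d{dy}+\frac12+it_i)v_1$, where $v_1$ also satisfies \eqref{vbound}. Apply a dyadic partition of unity to $v_1$, and separate the variable $x$ by Mellin inversion. This writes a smooth sum in terms of sums with $\frac12$-null test functions. For a product of two such sums we use
\[
V_1(y_1)V_2(y_2)=\frac1{2\pi}\int_\R y_2^{it}\,V^{(t)}(y_1y_2)\,dt,\qquad\widetilde{V^{(t)}}(s)=\widetilde V_1(s)\widetilde V_2(s-it).
\]
Hence, if $P$ is a smooth sum of length $X^a$ and $j\in\{1,2\}$, then up to a negligible error $P^j$ is a superposition of terms $x^{it'}\Sigma$, where
\[
\Sigma=\sum_n\frac{a(n)\chi(n)}{|n|^{1/2}}V\Bigl(\frac{|n|}N\Bigr),\qquad N\le X^{ja+\eps}.
\]
The coefficients $a(n)$ are $\eta_i$ if $j=1$, and $\eta_i*(\eta_i|\cdot|^{it})$ if $j=2$. The function $V$ is $\frac12$-null for the corresponding shifts. The superposition has mass $\lle1$ and decays rapidly in $t$ and $t'$.

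\emph{Step 2: the square-full part.} Let $\alpha=\mu^2a$ and write $a=h*\alpha$. Then $h$ is multiplicative, $h(p)=0$ and $|h(p^l)|\le4\cdot2^l$. For $\chi=\chi_{cb}$,
\[
\Sigma=\sum_m\frac{h(m)\chi(m)}{|m|^{1/2}}A(cb;V,N/|m|).
\]
Let $\Sigma^Y$ be the part with $|m|\le Y$, where $Y\le X$. We claim that
\begin{equation}\label{truncate}
\|\Sigma\|_{3/j}\lle q(b),\qquad\|\Sigma-\Sigma^Y\|_{3/j}\lle q(b)Y^{-1/120},
\end{equation}
where the norms refer to the measure $C^{-1}W(|c|/C)$ on all of $\I$. Indeed,
\[
\Sigma-\Sigma^Y=\frac1{2\pi i}\int_{(\eps)}\widetilde V(s)N^sD(\tfrac12+s;cb)\,\mathcal H(s)\,ds,\qquad\mathcal H(s)=\sum_{Y<|m|\ll N}\frac{h(m)\chi(m)}{|m|^{1/2+s}},
\]
and $\mathcal H\ll_\eps1$. Write $m=u^2m'$ with $u$ square-free, $m'$ cube-full and $(u,m')=1$. All primes in $\I$ have norm above $100$, so $\sum|h(m')||m'|^{-2/5}$ converges. The terms with $|m'|>Y^{1/2}$ therefore contribute $O(Y^{-1/20})$ to $\mathcal H$.

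In the other terms $|u|>Y^{1/4}$. For $u_1\ne u_2$ the character $c\mapsto\chi_c(u_1)^2\ov{\chi_c(u_2)}{}^2$ is non-principal because $r\ge3$. By the convexity bound on the line $\re w=\eps$, its sum against $W(|c|/C)$ is $\lle|u_1u_2|^{1/2}$. So for each $m'$ the sum over $u$ has mean square $\lle Y^{-1/4}+N^{1/2}/C$. As $N\le X^{11/10}$ and $C\ge X^{9/10}$, we get $\|\mathcal H\|_2^2\lle Y^{-1/10}$, and hence $\|\mathcal H\|_{12}\lle Y^{-1/120}$. Proposition \ref{prop:fourth} gives $\|D\|_{4/j}\lle q(b)$. H\"older's inequality now yields the second bound in \eqref{truncate}, and the first follows in the same way by including all $m$.

The same bounds hold for the $L^3$-norms in either random model. There the terms with $u_1\ne u_2$ are orthogonal, and the Euler product $D(\frac12+s)$ converges in every $L^p$, with bounded norm, uniformly for $\re s\ge\eps$.

Since $T\ll X^{2\kappa}$, we may therefore replace every $\Sigma$ by $\Sigma^Y$ on both sides of (i), at a cost $\lle X^{O(\kappa)}Y^{-1/120}$. For (ii), let $(P^2)^Y$ be the result of making this replacement in $P^2$. Then
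\[
\Av|PT|^3\ll1+\Av|(P^2)^YT^2|^2+X^{O(\kappa)}Y^{-1/120},
\]
and in the model $(P^2)^YT^2$ and $P^2T^2$ differ by $\lle X^{O(\kappa)}Y^{-1/120}$ in $L^2$.

\emph{Step 3: the sum over $c$.} Expand the short polynomials and the sums over $m$. We are left with $(YX^\kappa)^{O(1)}$ sums of the form
\begin{equation}\label{lastsum}
\sum_cW_1(|c|/C)\,\vartheta_1(c)\chi_c(\ell)A_1(cb)\ov{A_2(cb)},\qquad|\ell|\le(YX^\kappa)^{O(1)},
\end{equation}
where $W_1$ is $W$ times an imaginary power of $x$, and $\vartheta_1\in\Theta$. We impose $(c,b)=1$ by including $b^r$ in $\ell$. In (ii) the summand was non-negative before expanding, so we drop the other conditions on $c$.

In (i) we detect $[cb]=1$ by characters of $H$, and insert $\mu^2(c)=\sum_{d^2\mid c}\mu(d)$. Here $j=1$, so \eqref{Aflat} gives
\[
\sum_{|c|\le C/|d|^2}|A_i(cd^2b)|^2\lle\Bigl(\frac C{|d|^2}\Bigr)^{1/2}\Bigl(\frac{Cq(b)}{|d|}\Bigr)^{1/2}.
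\]
Thus, for a parameter $Y'\ge YX^\kappa$, the terms with $|d|>Y'$ contribute $\lle Cq(b)Y'^{-1/2}$ to \eqref{lastsum}. They contribute $\lle1/Y'$ to the corresponding mean value. In the other terms we replace $c$ by $cd^2$.

Next, take out of the variables of $A_1$ and $A_2$ their common factors with $\ell$. This changes $\ell$ to some $\ell'$ with the same radical, and leaves variables prime to $\ell$. Replace $\ell'$ by its $r$-th power free part, and remove the resulting condition $(c,\ell)=1$ by a M\"obius sum over $d'\mid(c,\ell)$. We now have sums as in Lemma \ref{lem:return}, with $g=d^2d'b(\rad\ell)^r$ and with $C/|d^2d'|$ in place of $C$, where $d=1$ in (ii). All auxiliary variables have norm $Y'^{O(1)}$.

If $Y'$ is a small enough power of $X$, Corollary \ref{cor:saving} applies with $\beta/2$ in place of $\beta$. The main terms recombine into mean values, which \eqref{means} identifies with the expectations for $\X$ in (i) and for $\X'$ in (ii). The total error in $\Av$ is
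\[
\lle Y'^{O(1)}X^{-\beta/(144r)}+(YX^\kappa)^{O(1)}Y'^{-1/2}+X^{O(\kappa)}Y^{-1/120},
\]
where the constants in the exponents depend only on $r$. Choose $Y'$, then $Y$, then $X^\kappa$ to be sufficiently small powers of $X$. The error is then a negative power of $X$.
\end{proof}

\subsection{Moments in the model}
Fix a non-increasing profile $\phi$ with $\phi=1$ on $(-\infty,1/2]$ and $\phi=0$ on $[1,\infty)$. For fixed $0<\delta<1$ put $\phi_\delta(u)=\phi(u/\delta)$, and define
\[
M_i=\sum_n\frac{\mu(n)\eta_i(n)\chi(n)}{|n|^{1/2}}\phi_\delta\Bigl(\frac{\log|n|}\cL\Bigr),\qquad U_i[f]=P_i[f]M_i,\qquad U^*_i[f]=P^*_i[f]M_i.
\]
For profiles $f_1,f_2$ put, with all integrals taken over $(0,\infty)$,
\begin{equation}\label{Bform}
\cB(f_1,f_2)=\frac1\delta\int\phi'^2\int f_1f_2+\frac{f_1(0)f_2(0)}2+\delta\int\phi^2\int f_1'f_2'.
\end{equation}

\begin{lem}\label{lem:model}
For $\chi=\X$ or $\X'$, the following hold as $X\to\infty$, uniformly in $b$ and $x$. Any smooth sum in them may be starred.
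\begin{enumerate}
\item[(a)] $\E\,U_1[f_1]\ov{U_1[f_2]}\,U_2[f_3]\ov{U_2[f_4]}=\cB(f_1,f_2)\cB(f_3,f_4)+o(1)$.
\item[(b)] Every fixed product of factors $U_i[f]$ and $\ov{U_i[f]}$ has expectation $O(1)$.
\item[(c)] $\E\,\ov{P_1[f_1]}M_1\,P_2[f_2]\ov{M_2}\;\ov{U_1[f_3]}\,U_2[f_4]=o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each smooth sum or mollifier is an integral of $L(\frac12+s,\eta_i\chi)^{e}$, where $s=z/\cL$. The exponent is $e=1$ for a smooth sum and $e=-1$ for a mollifier. Index the unconjugated factors by $l$ and the conjugated ones by $l'$, and let $\eta_{(l)},\eta_{(l')}$ be their characters. Since $r\ge3$, we have $\E\chi(p)=\E\chi(p)^2=0$. So the expectation of the product of the Euler products is
\[
\mathcal Z\cdot\prod_{l,l'}L^S\bigl(1+s_l+s_{l'},\eta_{(l)}\ov{\eta_{(l')}}\bigr)^{e_le_{l'}},\qquad\mathcal Z=\prod_p\mathcal Z_p.
\]
When the variables have non-negative real parts, $\mathcal Z_p=1+O(|p|^{-3/2})$ for $p\nmid b$ and $\mathcal Z_p=1+O(|p|^{-1})$ for $p\mid b$. The first derivatives of $\mathcal Z_p$ are bounded by the same error terms times $\log|p|$. In particular $\mathcal Z\ll(\log\cL)^{O(1)}$.

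Put all the variables $z$ on the line $\re z=1$. There every factor $(L^S)^{\pm1}$ is $O(\cL)$. By the rapid decay of the transforms of the profiles, we may restrict to $|z|\le\cL^{1/2}$. In this range the kernels are $1+o(1)$, and
\[
\zeta_F^S(1+s_l+s_{l'})=\frac{(\rho+o(1))\cL}{z_l+z_{l'}},\qquad L^S(1+s_l+s_{l'},\eta_1\ov\eta_2)=L^S(1,\eta_1\ov\eta_2)+o(1).
\]
The last value is finite and non-zero because $\eta_1\ne\eta_2$.

In (c) the total power of $\cL$ is $-2$, which proves the claim. In (a) and (b), every smooth sum is paired with its own mollifier. The powers of $\rho\cL$, of $L^S(1,\eta_1\ov\eta_2)$ and of its conjugate then cancel, and each $\mathcal Z_p$ equals $1$ at the origin. Since $\sum_{p\mid b}|p|^{-1}\log|p|\ll\log\cL$, we get $\mathcal Z=1+o(1)$. The remaining factors are bounded by a polynomial in the $|z|$, which proves (b).

By dominated convergence, the limit in (a) is a product of two integrals, the first being
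\[
\frac1{(2\pi i)^4}\int\widehat{f_1}(z_1)\widehat{\phi_\delta}(z_2)\widehat{f_2}(z_3)\widehat{\phi_\delta}(z_4)\frac{(z_1+z_4)(z_2+z_3)}{(z_1+z_3)(z_2+z_4)}\,dz_1\cdots dz_4.
\]
Write $1/(z_1+z_3)=\int_0^\infty e^{-u(z_1+z_3)}du$, do the same for $1/(z_2+z_4)$, and expand the numerator. The integral becomes
\[
\int f_1f_2\int\phi_\delta'^2+\int(f_1f_2)'\int\phi_\delta\phi_\delta'+\int f_1'f_2'\int\phi_\delta^2=\cB(f_1,f_2).\qedhere
\]
\end{proof}

\section{Mixed Moment}

We choose three exponents:
\[
\delta_1=\frac{\kappa(1/4)}{10},\qquad\delta_2=\frac{\delta_1^2}{128},\qquad0<\delta\le\min\bigl(\delta_1,\kappa(\delta_2)\bigr).
\]
The mollifier exponent $\delta$ will be fixed last, and we assume $|b|\le X^\delta$. We use the profiles
\[
f_0(u)=\phi\Bigl(\frac u{\delta_1}\Bigr),\quad f_+(u)=\phi\Bigl(\frac{u-1/2}{\delta_2}\Bigr),\quad f_-=f_+^*,\quad f_\infty(u)=\phi\Bigl(\frac{u-1}{\delta_1}\Bigr).
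\]
Thus $f_-$ vanishes for $u\ge(1-\delta_2)/2$. The difference $f_+-f_-$ takes values in $[0,1]$ and is supported in $[\frac12-\delta_2,\frac12+\delta_2]$. Put
\[
\Omega=\frac1\delta\int_0^\infty\phi'^2,\qquad I=\int_0^\infty f_0\ge\frac{\delta_1}2.
\]
By \eqref{Bform}, $\cB(f,f')=\Omega\int_0^\infty ff'+O(1)$ for any two of these profiles. In this section the constants in $O(\cdot)$ do not depend on $\delta$, while $o(1)$ refers to $X\to\infty$ with $\delta$ fixed.

Define the mollified central values and the amplifiers by
\[
G_i=L_iM_i,\qquad R_i=U_i[f_0].
\]
By \eqref{vbound}, up to a negligible error each product of $M_i$, $R_i$ and their conjugates that occurs below is a polynomial $T$ allowed in Proposition \ref{prop:transfer}(i) with $\beta=1/4$. Using \eqref{AFE} with $f=f_+$, we write the mixed moment as
\begin{equation}\label{mixed}
\Av\bigl(G_1\ov{G_2}\,\ov{R_1}R_2\bigr)=S_1+S_2,
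\end{equation}
where
\[
S_1=\Av\bigl(U_1[f_+]\,\ov{G_2}\,\ov{R_1}R_2\bigr),\qquad S_2=\Av\bigl(\epsilon_1\ov{P_1^*[f_-]}M_1\,\ov{G_2}\,\ov{R_1}R_2\bigr).
\]

\subsection{The main term $S_1$}
The profile $f_\infty^*$ vanishes for $u\ge-\delta_1/2$. So \eqref{vbound} and \eqref{AFE} give $L_2=P_2[f_\infty]+O(X^{-100})$. Proposition \ref{prop:transfer}(i) and Lemma \ref{lem:model}(a) now show that
\begin{equation}\label{S1}
S_1=\cB(f_+,f_0)\cB(f_0,f_\infty)+o(1)=\Omega^2I^2+O(\Omega)+o(1).
\end{equation}

\subsection{Estimate of $S_2$}
By \eqref{AFE}, $\epsilon_1\ov{L_2}=\epsilon_1\ov{\epsilon_2}L_2$. The Gauss sums cancel in $\epsilon_1\ov{\epsilon_2}$, which equals $\eta_1\ov\eta_2(c)$ times a constant of modulus one. Hence
\begin{equation}\label{S2}
|S_2|=\Bigl|\Av\Bigl(\eta_1\ov\eta_2(c)\,\ov{P_1^*[f_-]}M_1\,P_2[f_\infty]\ov{M_2}\;\ov{R_1}R_2\Bigr)\Bigr|+o(1)=o(1),
\end{equation}
by the complex conjugate of Proposition \ref{prop:transfer}(i) and by Lemma \ref{lem:model}(c).

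\subsection{The terms near $\sqrt X$}
Split $G_1=G'+G''$, where
\[
G'=U_1[f_-]+\epsilon_1\ov{P_1^*[f_-]}M_1,\qquad G''=U_1[f_+-f_-].
\]
Note also that $|G_2|\le|U_2[f_+]|+|U_2^*[f_-]|$. We pair $G''$ and $G_2$ each with the amplifier of the \emph{other} $L$-function. Proposition \ref{prop:transfer}(i) and Lemma \ref{lem:model}(a) give
\[
\Av|G''R_2|^2\le2\delta_2\Omega^2I+O(\Omega)+o(1),\qquad\Av|G_2R_1|^2\le4\Omega^2I+O(\Omega)+o(1).
\]
Since $\sqrt{8\delta_2}=\delta_1/4\le I/2$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{middle}
\Av|G''G_2R_1R_2|\le\tfrac12\Omega^2I^2+O(\Omega)+o(1).
\end{equation}

\subsection{Gluing the pieces}
Let $\mathcal N$ be the set of $c\in\cC$ with $|c|\le C$ and $L_1L_2\ne0$. The summand in \eqref{mixed} is supported on $\mathcal N$. So \eqref{S1}, \eqref{S2} and \eqref{middle} imply
\[
\Av\bigl(1_{\mathcal N}|G'G_2R_1R_2|\bigr)\ge\tfrac12\Omega^2I^2-O(\Omega)-o(1).
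\]
We now fix $\delta$ so small that the right side is at least $1$ for all large $X$. From here on implied constants may depend on $\delta$.

We have $|G'|\le|U_1[f_-]|+|U_1^*[f_-]|$. Proposition \ref{prop:transfer}(ii), with $\beta=\delta_2$ and $T=M_1$, and Lemma \ref{lem:model}(b) give $\Av|G'|^3\ll1$. Proposition \ref{prop:transfer}(i) and Lemma \ref{lem:model}(b) give $\Av|G_2R_1R_2|^2\ll1$. By H\"older's inequality,
\[
1\le(\Av1_{\mathcal N})^{1/6}\bigl(\Av|G'|^3\bigr)^{1/3}\bigl(\Av|G_2R_1R_2|^2\bigr)^{1/2}\ll(\Av1_{\mathcal N})^{1/6}.
\]
Therefore $\#\mathcal N\gg\Delta_bX/q(b)$, uniformly for $r$-th power free $b$ with $|b|\le X^\delta$.

Let $b$ run over the elements with $q(b)\le X^{\delta/r}$ in which every prime factor has exponent between $2$ and $r-1$. For $1\ne c\in\mathcal N$, the character $\chi_{cb}$ has order $r$, is trivial at every place of $S$, and has conductor of norm at most $X$. Different pairs $(c,b)$ give different characters. The Euler factors at $S$ are finite and non-zero at $s=1/2$. So the number of characters counted in Theorem \ref{thm:main} is
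\[
\gg X\sum_{|n|\le X^{\delta/r}}\mu^2(n)\prod_{p\mid n}\frac{r-2}{|p|+1}\gg X(\log X)^{r-2}.
\]

Finally, a character of order $r$ is determined, up to $O(1)$ choices, by its restrictions to the local unit groups outside $S$. Each of these groups has $r-1$ non-trivial characters of order dividing $r$. Hence
\[
\#\sF_r(X)\ll\sum_{|n|\le X}\mu^2(n)\prod_{p\mid n}(r-1)\ll X(\log X)^{r-2},
\]
which completes the proof of Theorem \ref{thm:main}. \qed

\begin{rem}
The proportion obtained is very small, and we have not computed it. The argument uses the factorization of the degree two $L$-function, so it does not cover twists of a cusp form on $\mathrm{GL}(2)$ over $F$. It also needs the roots of unity in $F$, through \eqref{recip} and Lemma \ref{lem:FE}. In particular, it does not give a positive proportion for cubic Dirichlet characters over $\Q$.
\end{rem}

\end{document}
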